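\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mix}{mix}
\DeclareMathOperator{\tv}{tv}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title[Analytic Capacity and the FK-Ising Model]{Analytic Capacity and Removable Sets in the Critical Planar FK-Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

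\begin{abstract}
We determine the effect of an arbitrary finite set of defective bonds on the critical Ising model on the square lattice. Deleting the bonds lowers the energy density at any other edge by an amount comparable, with absolute constants, to the analytic capacity of the deleted set seen from that edge. For slightly thickened sets the ratio tends to $1/\pi$ in the scaling limit, which extends the Hongler--Smirnov formula to all bounded domains, of any connectivity. The mixing coefficient of the set in the FK representation is also given by its analytic capacity. As a result, a compact set is invisible to the critical model exactly when it is removable for bounded holomorphic functions. A defect of finite length is invisible exactly when it is purely unrectifiable.

The upper bounds come from testing the fermionic observable against solutions of a Bers--Vekua equation whose mass is carried by the defect. The lower bounds come from testing the integral of its square against bounded holomorphic functions.
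\end{abstract}

\maketitle

\section{Introduction}

The \emph{Ising model} on $\mathbb Z^2$ has a conformally invariant scaling limit at its critical point. Proofs of this rest on the \emph{fermionic observables} of Smirnov \cite{Sm} and Chelkak--Smirnov \cite{CS}. The simplest local quantity which feels the shape of the domain is the \emph{energy density}, the correlation of two neighbouring spins. Hongler and Smirnov \cite{HS} showed that, in a smooth simply connected domain of mesh size $\delta$ with free boundary condition, it falls short of its full-plane value by $\frac{\delta}{\pi}|\varphi'(a)|+o(\delta)$. Here $\varphi$ is the Riemann map sending the point of observation $a$ to $0$. Chelkak, Hongler and Izyurov \cite{CHI} then proved convergence of the correlations of all primary fields in finitely connected domains; see \cite{BIVW} for the relation of these limits to Szeg\H{o} kernels.

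These results leave two related questions open. What is the energy density in a domain with infinitely many, possibly degenerate, boundary components? And which compact sets does the model see at all? That is, along which sets can one alter the couplings without changing the scaling limit? For the random walk, the answer to the second question is Kakutani's: the sets of zero logarithmic capacity. To our knowledge no answer was available for the Ising model.

The energy field has scaling dimension one. In terms of the mixing rate of Duminil-Copin and Manolescu \cite{DM}, a box of size $r$ has influence of order $r/R$ at distance $R$. Dimension counting therefore predicts that defects of dimension less than one are irrelevant and that those of dimension greater than one are relevant. It makes no prediction in dimension one. There, the exact solution of a straight defect line \cite{Ba,MP} shows an effect which survives in the limit.

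We answer both questions in terms of the \emph{analytic capacity}, introduced by Ahlfors \cite{Ah} for the study of Painlev\'e's problem. In particular, the marginal case is decided by rectifiability and not by size. A segment is visible, while the four-corner Cantor set, which has comparable length in every disc centred on it, is not.

\subsection{Discrete Setting}

\subsubsection*{FK-Ising Model}
We regard $\mathbb Z^2$ as a subset of $\C$ and identify each edge with its midpoint. Let $\PP$ be the critical FK-Ising measure on $\mathbb Z^2$: the unique infinite-volume random-cluster measure with cluster weight $2$ and edge parameter $p=2-\sqrt2$. We use its standard properties (FKG inequality, comparison of boundary conditions, finite energy, self-duality) as found in \cite{Gr}.

Throughout, $S$ is a finite nonempty set of edges. For $\xi\in\{0,1\}^S$, let $\PP^\xi_S$ be $\PP$ conditioned on the configuration in $S$ being $\xi$. We write $\PP^0_S$ and $\PP^1_S$ when all of $S$ is closed or open. Any change of the edge parameters on $S$ produces a mixture of the measures $\PP_S^\xi$. The measure $\PP^0_S$ is coupled to the Ising model $\langle\cdot\rangle_S$ in which the bonds of $S$ are deleted. For an edge $a=\{z,z'\}\notin S$, the \emph{energy deficit} is
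\[
\cE_S(a):=\tfrac{\sqrt2}{2}-\langle\sigma_z\sigma_{z'}\rangle_S=\tfrac2p\Big(\PP^0_S[a\text{ closed}]-\tfrac12\Big).
\]
It is nonnegative and increasing in $S$. For an open set $V\supset S$, define
\[
\mix(S,V):=\sup_A\frac{\PP^0_S[A]}{\PP[A]}-1,\qquad \tv(S,V):=\max_\xi\,\sup_A\big|\PP^\xi_S[A]-\PP[A]\big|,
\]
where $A$ ranges over events of positive probability which depend only on the edges outside $V$.

\subsubsection*{Analytic Capacity}
For a compact $K\subset\C$ and $a\notin K$, set
\[
\gamma_K(a):=\sup|f'(a)|,\qquad \gamma(K):=\sup|f'(\infty)|,
\]
over holomorphic $f$ on $\C\setminus K$ with $|f|\le1$, where $f'(\infty):=\lim_{z\to\infty}z(f(z)-f(\infty))$. Thus $\gamma(K)$ is the \emph{analytic capacity} of $K$. The quantity $\gamma_K(a)$ is the analytic capacity seen from $a$, also called the \emph{Carath\'eodory metric}. It is continuous in $a$, and the supremum is attained by a function with $f(a)=0$. One has $\gamma(K)=0$ if and only if all bounded holomorphic functions on $\C\setminus K$ are constant.

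The \emph{diamond} of an edge is the closed square having that edge as a diagonal. The diamonds tile the plane, and an edge and its dual edge have the same one. We write $K_S$ for the union of the diamonds of the edges of $S$.

We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants are absolute unless we say otherwise.

\subsection{Statement of the Theorems}

The first result is not asymptotic and makes no assumption on the shape of $S$.

\begin{thm}\label{thm:uniform}
For every $S$ and every edge $a\notin S$, we have $\cE_S(a)\asymp\gamma_{K_S}(a)$.
\end{thm}

\begin{proof}
If $\dist(a,S)$ exceeds a large absolute constant, the two inequalities are Proposition~\ref{prop:upper} and Corollary~\ref{cor:lower}. Otherwise both sides are $\asymp1$, by Lemmas~\ref{lem:single} and~\ref{lem:cap}(a) and the trivial bound $\cE_S\le2$.
\end{proof}

The second result identifies the scaling limit.

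\begin{thm}\label{thm:limit}
Let $K\subset\C$ be any nonempty compact set and $a\notin K$. Let $r_\delta\to0$ and $r_\delta/\delta\to\infty$ as $\delta\downarrow0$, and put $S_\delta:=\{e:\dist(\delta e,K)\le r_\delta\}$. If $a_\delta$ are edges with $\delta a_\delta\to a$, then
\[
\lim_{\delta\downarrow0}\delta^{-1}\cE_{S_\delta}(a_\delta)=\frac1\pi\gamma_K(a).
\]
\end{thm}

\begin{proof}
The lower limit is bounded in Corollary~\ref{cor:liminf} and the upper limit in Proposition~\ref{prop:limsup}.
\end{proof}

Taking $K=\partial\Omega$ gives the energy density with free boundary condition in an arbitrary bounded domain $\Omega$. If $\Omega$ is simply connected, the Schwarz lemma gives $\gamma_K(a)=|\varphi'(a)|$, in agreement with \cite{HS}. By duality, both theorems hold with the opposite sign under $\PP^1_S$.

The third result concerns the whole configuration far from $S$.

\begin{thm}\label{thm:mixing}
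There is an absolute constant $R_0$ such that, if $R\ge R_0$ and $S\subset B(0,R)$, then
\[
\mix\big(S,B(0,4R)\big)\asymp\frac{\gamma(K_S)}R,\qquad \tv\big(S,B(0,4R)\big)\lesssim\frac{\gamma(K_S)}R .
\]
\end{thm}

\begin{proof}
Ratios of probabilities are determinants by Proposition~\ref{prop:det}. These are estimated in Section~\ref{sec:mixing}, where the proof is completed.
\end{proof}

\subsubsection*{Application: Removable Sets}
We say that $(S_\delta)$ \emph{discretises} a nonempty compact set $K$ if the sets $\delta K_{S_\delta}$ contain $K$ and converge to it in the Hausdorff distance. For instance, one may take the edges whose diamonds meet $\delta^{-1}K$.

\begin{cor}\label{cor:removable}
Let $(S_\delta)$ discretise $K$. The following are equivalent:
\begin{enumerate}
\item $\gamma(K)=0$;
\item $\cE_{S_\delta}(a_\delta)=o(\delta)$ whenever $\delta a_\delta\to a\notin K$;
\item $\mix(S_\delta,\delta^{-1}V)\to0$ for every bounded open $V\supset K$.
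\end{enumerate}
When they hold we call $K$ \emph{Ising-removable}. In that case also $\tv(S_\delta,\delta^{-1}V)\to0$ for every such $V$.
\end{cor}

\begin{proof}
By Montel's theorem, $\gamma_{\delta K_{S_\delta}}\to\gamma_K$ locally uniformly off $K$. So (1) and (2) are equivalent by Theorem~\ref{thm:uniform}. Since $\delta\gamma(K_{S_\delta})\ge\gamma(K)$, Theorem~\ref{thm:mixing} shows that (3) implies (1). The remaining assertions are Proposition~\ref{prop:invisible}.
\end{proof}

\subsubsection*{Other Implications}
The geometric theory of analytic capacity now applies to the Ising model. A compact set of finite length is Ising-removable if and only if it meets every rectifiable curve in zero length, by the theorems of Calder\'on \cite{Ca} and David \cite{Da}. By Tolsa's theorems, a general compact set is Ising-removable if and only if it carries no nonzero measure of linear growth and finite Menger curvature \cite{To1}, and this property is bi-Lipschitz invariant \cite{To2}.

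For a quantitative example, let $C_n\subset[0,1]^2$ be the $n$-th generation of the four-corner Cantor set, which consists of $4^n$ squares of side $4^{-n}$. Let $S$ be the set of edges whose diamonds meet $4^nC_n$, and let $R=4^{n+1}$. We have $\gamma(C_n)\asymp n^{-1/2}$ by \cite{MTV}, and $\gamma$ is semiadditive by \cite{To1}. Hence
\[
\mix\big(S,B(0,4R)\big)\asymp(\log R)^{-1/2}.
\]
A straight slit made of the same number of edges has mixing coefficient $\asymp1$.

We do not know whether the condition $r_\delta/\delta\to\infty$ can be dropped from Theorem~\ref{thm:limit}. For general discretisations we only obtain the bounds up to constants of Theorem~\ref{thm:uniform}.

\subsection{Structure of the Paper}
Section~\ref{sec:obs} expresses probabilities through the Kac--Ward Green's function, and derives the local relations satisfied by the observable and by its square. Section~\ref{sec:massive} takes place in the continuum and constructs test functions whose energy is controlled by analytic capacity. In Section~\ref{sec:reg} we prove estimates on the observable which are uniform in $S$, and deduce the upper bound in Theorem~\ref{thm:uniform}. Section~\ref{sec:ident} contains the lower bounds and the identification of the limit. Section~\ref{sec:mixing} treats the mixing coefficients. The asymptotics of the full-plane Green's function are computed in the Appendix.

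\section{Fermionic Observable}\label{sec:obs}

In this section we set up the discrete formalism. The connection between the inverse Kac--Ward matrix and fermionic observables is known \cite{Li2,CCK}, as is the fact that the critical transition matrix is a contraction \cite{Li1}. The integral of the square is due to Smirnov \cite{Sm}. We include the computations because we need them at every vertex next to $S$.

\subsection{Kac--Ward Green's Function}
Write $(z,\eta)$, with $\eta\in\{1,i,-1,-i\}$, for the oriented edge from $z$ to $z+\eta$. Put $x=\sqrt2-1=1-p$ and $\lambda=e^{i\pi/4}$. The \emph{Kac--Ward transition matrix} $\Lambda$ acts on functions of oriented edges by
\[
(\Lambda X)(z,\eta):=\big(MX(z+\eta,\cdot)\big)(\eta),\qquad (Mo)(\eta):=x\big(o(\eta)+\lambda\,o(i\eta)+\bar\lambda\,o(-i\eta)\big).
\]
The four orthogonal functions $1,\bar\eta,\eta,\eta^2$ are eigenvectors of $M$, with eigenvalues
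\begin{equation}\label{eq:eig}
1,\quad 1,\quad -x^2,\quad -x^2 .
\end{equation}
So $\Lambda$ is a contraction on $\ell^2$.

\begin{prop}\label{prop:green}
The limit $G:=\lim_{t\uparrow1}(I-t\Lambda)^{-1}$ exists entrywise. It satisfies $(I-\Lambda)G=G(I-\Lambda)=I$, and for $z\ne z'$
\begin{equation}\label{eq:green}
G\big((z,\eta),(z',\eta')\big)=-\frac1{4\pi}\Big(\frac{\eta'}{z-z'}+\frac{\bar\eta}{\bar z-\bar z'}\Big)+O(|z-z'|^{-2}).
\end{equation}
\end{prop}

The proof is in the Appendix. When a set of edges indexes a submatrix, both orientations of each edge are included. Since $t\Lambda$ is a contraction, $\re\langle(I-t\Lambda)X,X\rangle\ge\frac12\|(I-t\Lambda)X\|^2$. Therefore, for every finite set $T$,
\begin{equation}\label{eq:accretive}
G_{TT}+G_{TT}^*\ge I,\qquad\text{and so}\qquad\|G_{TT}^{-1}\|\le2 .
\end{equation}
Define
\[
G^S:=G-G_{\cdot S}\,G_{SS}^{-1}\,G_{S\cdot},\qquad \Delta:=G^S-G .
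\]

\begin{prop}\label{prop:det}
Let $T$ be a finite set of edges disjoint from $S$, and let $\vec a$ be either orientation of an edge $a\notin S$. Then
\[
\bigg(\frac{\PP^0_S[T\text{ closed}]}{\PP[T\text{ closed}]}\bigg)^2=\det\big(I+G_{TT}^{-1}\Delta_{TT}\big),\qquad \cE_S(a)=2\Delta(\vec a,\vec a),\qquad G_{aa}=\frac1{2p}I .
\]
\end{prop}

\begin{proof}
For a finite subgraph $\mathsf G$, let $Z_{\mathsf G}$ be the generating function of its even subgraphs, with weight $tx$ per edge. The Kac--Ward formula (\cite{KW}; see \cite{CCK} for a proof) states that $Z_{\mathsf G}^2=\det(I-t\Lambda_{\mathsf G})$, where $\Lambda_{\mathsf G}$ is the submatrix of $\Lambda$ indexed by the edges of $\mathsf G$. Under the free FK-Ising measure on $\mathsf G$ with $\tanh\beta=tx$, the set $T$ is closed with probability $(1-tx)^{|T|}Z_{\mathsf G\setminus T}/Z_{\mathsf G}$. By Jacobi's identity, the square of $Z_{\mathsf G\setminus T}/Z_{\mathsf G}$ is the $T\times T$ minor of $(I-t\Lambda_{\mathsf G})^{-1}$.

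Let $\mathsf G\uparrow\mathbb Z^2$, using the Neumann series. Then let $t\uparrow1$, using the left-continuity of the free measure in the edge parameter. This gives $\PP[T\text{ closed}]^2=p^{2|T|}\det G_{TT}$. Applying this to $S\cup T$ and to $S$, we get $\PP^0_S[T\text{ closed}]^2=p^{2|T|}\det G^S_{TT}$. The first formula follows.

Denote the direction of an oriented edge $e$ by $\eta_e$ and its reversal by $-e$. The symmetries
\begin{equation}\label{eq:sym}
\Lambda(e,e')\in(\eta_{e'}\bar\eta_e)^{1/2}\R,\qquad\Lambda(-e',-e)=\overline{\Lambda(e,e')}
\end{equation}
pass to $G$ and $G^S$. They force the $2\times2$ blocks $G_{aa}$ and $G^S_{aa}$ to be real multiples of the identity. These multiples are positive by \eqref{eq:accretive}, since a Schur complement of a matrix with positive definite real part has the same property. Hence $\PP^0_S[a\text{ closed}]=p\,G^S(\vec a,\vec a)$ and $\frac12=p\,G(\vec a,\vec a)$.
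\end{proof}

\begin{lem}\label{lem:single}
We have $\cE_S(a)\gtrsim\dist(a,S)^{-2}$.
\end{lem}

\begin{proof}
By monotonicity we may assume $S=\{e\}$. Proposition~\ref{prop:det} and \eqref{eq:green} give
\[
\cE_{\{e\}}(a)=-4p\sum_{\vec e}G(\vec a,\vec e)\,G(\vec e,\vec a)=\frac p{\pi^2|e-a|^2}+O(|e-a|^{-3}).
\]
It remains to see that the states of any two edges have strictly positive covariance. By monotonicity and the FKG inequality, this covariance is at least the expectation of the conditional covariance given all other edges. The latter is nonnegative. It is positive when the rest of a cycle through $a$ and $e$ is open and all other edges touching that cycle are closed.
\end{proof}

\subsection{Local Relations and the Integral of the Square}
Fix $a\notin S$ with an orientation. After a rotation of the lattice we may assume $\vec a=(z_0,1)$. Put
\[
X:=G^S(\cdot,\vec a),\qquad\mu:=G_{SS}^{-1}G_{S\vec a},
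\]
with $\mu$ extended by zero off $S$. Then
\begin{equation}\label{eq:X}
X=G(\mathbf 1_{\vec a}-\mu),\qquad X-\Lambda X=\mathbf 1_{\vec a}-\mu,\qquad X|_S=0 .
\end{equation}
By \eqref{eq:sym}, both $X(z,\eta)$ and $\mu(z,\eta)$ lie in $\bar\eta^{1/2}\R$.

\begin{defn}
The \emph{fermionic observable} at an edge $e$ is $F(e):=X(\vec e)+X(-\vec e)$. Its \emph{local values} at a vertex $z$ are $F_z(\eta):=X(z,\eta)+(\Lambda X)(z+\eta,-\eta)$. A superscript $0$ denotes the corresponding objects built from $G$ in place of $G^S$.
\end{defn}

The two summands of $F(e)$ are its projections onto two orthogonal lines. In particular
\begin{equation}\label{eq:EF}
\cE_S(a)=2\re(F-F^0)(a),\qquad|\Delta(\vec e,\vec a)|\le|(F-F^0)(e)| .
\end{equation}
Let $e=z+\eta/2$. From \eqref{eq:X} we read off the following.
\begin{itemize}
\item If $e\notin S$, then $F_z(\eta)=F(e)$. The only exception is $F_{z_0+1}(-1)=F(a)-1$.
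\item If $e\in S$, then $F(e)=0$ and $F_z(\eta)=\mu(z+\eta,-\eta)$, so that
\begin{equation}\label{eq:bc}
\eta F_z(\eta)^2=-|F_z(\eta)|^2 .
\end{equation}
\item If all four edges at $z$ belong to $S$, then $F_z\equiv0$.
\end{itemize}
The phase condition on $X$ means that $X(z,\eta)=c_0+\bar c_0\bar\eta+c_1\eta+\bar c_1\eta^2$ for some $c_0,c_1\in\C$ depending on $z$. Using \eqref{eq:eig} and $(1-x^2)/(1+x^2)=1/\sqrt2$, we obtain
\begin{equation}\label{eq:local}
F_z(\eta)=2c_0+q_z\eta+\tfrac1{\sqrt2}\bar q_z\eta^2,\qquad q_z:=(1+x^2)c_1 .
\end{equation}
Define
\[
\nu(z):=\sum_{\eta:\,z+\eta/2\in S}\eta F_z(\eta),\qquad D(z):=4\sqrt2\,|q_z|^2+\sum_{\eta:\,z+\eta/2\in S}|F_z(\eta)|^2 .
\]
For a function on edges, $\osc_z$ denotes its oscillation over the four edges at $z$.

\begin{lem}\label{lem:local}
At every vertex $z$,
\begin{equation}\label{eq:CR}
\sum_\eta\eta F(z+\eta/2)=-\nu(z)-\mathbf 1_{z=z_0+1}.
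\end{equation}
If $z$ is not an endpoint of $a$, then $(\osc_zF)^2\lesssim D(z)$ and
\begin{equation}\label{eq:lap}
\sum_\eta\eta F(z+\eta/2)^2=D(z).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:local}, the four local values differ by $O(|q_z|)$, and they satisfy $\sum_\eta\eta F_z(\eta)=0$ and $\sum_\eta\eta F_z(\eta)^2=4\sqrt2|q_z|^2$. Now use the relations between $F_z$ and $F$ listed above, together with \eqref{eq:bc}.
\end{proof}

The next lemma says that the form $\re(F^2dz)$ extends to a closed form across $S$.

\begin{lem}\label{lem:closed}
There is an antisymmetric real function $J$ on the oriented edges other than $\pm\vec a$ whose sum around every face not adjacent to $a$ is zero, such that
\[
J(z,\eta)=\re\big(\eta F(z+\eta/2)^2\big)\quad\text{off }S,\qquad\qquad\sum_S|J|\lesssim\|\mu\|_2^2 .
\]
An edge of $S$ on which $J\neq0$ shares a vertex with an edge outside $S$.
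\end{lem}

\begin{proof}
Let $c$ be the centre of the face lying between the directions $\eta$ and $i\eta$ at $z$, and put $\kappa:=\sqrt2(c-z)=\lambda\eta$. By \eqref{eq:local}, the difference
\[
Z:=F_z(\eta)-F_z(i\eta)=\sqrt2\,(\bar\lambda q_z\eta+\bar q_z\eta^2)
\]
satisfies $\kappa Z=\bar Z$, so $\kappa^{1/2}Z$ is real. Hence the number
\[
Y(z,c):=2\big(\im\kappa^{1/2}F_z\big)^2=|F_z|^2-\re(\kappa F_z^2)
\]
is the same whether $F_z$ is evaluated at $\eta$ or at $i\eta$. For a face $c$ adjacent to the edge $(z,\eta)$, set
\[
J(z,\eta):=\tfrac1{\sqrt2}\big(Y(z+\eta,c)-Y(z,c)\big).
\]
Off $S$ this equals $\re(\eta F^2)$. On $S$, \eqref{eq:bc} gives $Y(z,c)=(1+2^{-1/2})|F_z(\eta)|^2$, and likewise at the other endpoint. So $J$ does not depend on the choice of $c$, and all the assertions follow.
\end{proof}

\section{Massive Holomorphic Functions}\label{sec:massive}

This section takes place in the continuum. For $L\geq1$, a connected open set $U\subset\C\setminus K$ is called \emph{$L$-separated} if $\diam U\le L\dist(U,K)$. In statements about such sets, constants may depend on $L$.

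\subsection{Basic Properties of $\gamma_K$}

\begin{lem}\label{lem:cap}
Let $w\notin K$ and $\rho:=\dist(w,K)$.
\begin{enumerate}
\item[(a)] We have $\gamma_K(w)\le1/\rho$. If $K=K_S$, then $\gamma_K(w)\gtrsim(1+\rho)^{-2}$.
\item[(b)] If $w$ and $a$ lie in the same $L$-separated set, then $\gamma_K(w)\asymp\gamma_K(a)$.
\item[(c)] If $K\subset B(0,3R/2)$ and $2R\le|w|\le5R$, then $\gamma_K(w)\asymp\gamma(K)/R^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), use Cauchy's estimate, and the test function $1/(4(z-e))$ with $e\in S$ nearest to $w$.

For (b) and (c), let $f$ be extremal at $w$ with $f(w)=0$, and let $f_\infty$ be extremal at $\infty$ with $f_\infty(\infty)=0$. Consider the three functions
\[
f(z)\frac{(z-a)^2}{(z-w)^2}-f'(w)\frac{(w-a)^2}{z-w},\qquad\frac{w^2f(z)}{(z-w)^2}-\frac{w^2f'(w)}{z-w},\qquad\frac{(z-w)^2f_\infty(z)-f'_\infty(\infty)z}{w^2}.
\]
They are holomorphic on $\hat\C\setminus K$. The first is $O(1)$ near $K$ under the hypothesis of (b), and the other two under that of (c). By the maximum principle they are $O(1)$ everywhere. Their derivatives at $a$, $\infty$ and $w$ are, respectively, $f'(w)$, $-w^2f'(w)$ and $-f_\infty'(\infty)/w^2$.
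\end{proof}

\subsection{Test Functions}
We now place a unit mass on $K$ and solve the Bers--Vekua equation $\bar\partial g=\mathbf 1_K\bar g$. The tool is the \emph{similarity principle} \cite{Be,Ve}, which was applied to limits of near-critical Ising observables in \cite{Pa}. Related quadratic expressions for analytic capacity appear in \cite{Mu,Me}.

\begin{prop}\label{prop:test}
Let $K$ be compact and $w\notin K$. There is a continuous function $\ell$ on $\C$, holomorphic off $K$ and vanishing at $\infty$, such that $u(z):=\frac1{z-w}+\ell(z)$ satisfies
\begin{equation}\label{eq:test}
\int_K|u|^2+\int_\C|\nabla\ell|^2\lesssim\gamma_K(w).
\end{equation}
Moreover, $|\ell|\lesssim\gamma_K(w)$ on every $L$-separated set $U$ containing $w$.
\end{prop}

\begin{proof}
Write $\gamma=\gamma_K(w)$ and $\mathcal T\phi(z):=\frac1\pi\int_K\frac{\phi(y)}{z-y}\,d^2y$. For $\zeta\in\C$, consider the equation
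\[
g=\frac\zeta{z-w}+\mathcal T\bar g .
\]
If $g$ is a solution, put $s:=\mathcal T(\bar g/g)$, the ratio being taken as $0$ where $g=0$. Then $ge^{-s}$ is holomorphic off $w$, has at most a simple pole at $w$, and vanishes at $\infty$. Hence
\begin{equation}\label{eq:similarity}
g(z)=\frac{\zeta\,e^{s(z)-s(w)}}{z-w}.
\end{equation}
In particular $g=0$ if $\zeta=0$. The real-linear map $g\mapsto\mathcal T\bar g$ is compact on $C(K)$, so the Fredholm alternative gives a unique solution $g_\zeta$ for each $\zeta$.

By real-linearity, $g_\zeta=\zeta u+\bar\zeta v$, where
\[
u=\frac1{z-w}+\ell,\qquad\ell=\mathcal T\bar v,\qquad v=\mathcal T\bar u .
\]
By \eqref{eq:similarity}, $g_\zeta$ has no zeros when $|\zeta|=1$. So $|u|\ne|v|$ everywhere, and thus $|v|<|u|$, since this holds near $w$. The function $v/u$ is therefore admissible in the definition of $\gamma$, and its derivative at $w$ is $v(w)$. Next,
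\[
\bar\partial(uv)=\mathbf 1_K(|u|^2+|v|^2)+\pi v(w)\delta_w,\qquad uv=O(|z|^{-2}).
\]
Integrating over the plane gives
\begin{equation}\label{eq:uv}
\int_K(|u|^2+|v|^2)=-\pi v(w)\le\pi\gamma .
\end{equation}
Since $\int|\nabla\ell|^2=4\int|\bar\partial\ell|^2=4\int_K|v|^2$, this proves \eqref{eq:test}.

For the pointwise bound, let $h:=(z-w)u=1+(z-w)\ell$. The function $u^2-(z-w)^{-2}$ has at most a simple pole at $w$ and is $O(|z|^{-2})$ at infinity. Off $w$, its $\bar\partial$-derivative is $2\cdot\mathbf 1_Ku\bar v$. Therefore
\[
h(z)^2-1=\frac{2(z-w)}\pi\int_Ku\bar v\,\frac{y-w}{z-y}\,d^2y,\qquad|h(z)^2-1|\le\gamma|z-w|\Big(1+\frac{|z-w|}{\dist(z,K)}\Big),
\]
where we used \eqref{eq:uv}. On a connected set containing $w$ on which $|h^2-1|<1$, we have $\re h>0$, and hence $|h-1|\le|h^2-1|$. With $\rho=\dist(w,K)$ and $\gamma\le1/\rho$, this gives $|\ell|\le2\gamma$ on $B(w,\rho/2)$. It also gives $|\ell|\le(1+L)\gamma$ on $U$ if $(1+L)\gamma\diam U<1$. In the remaining case, $|h|\lesssim1$ on $U$, so that $|\ell|\lesssim1/\rho\lesssim1/\diam U\lesssim\gamma$ on $U\setminus B(w,\rho/2)$.
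\end{proof}

\section{Discrete Regularity Theory}\label{sec:reg}

Here we prove estimates on $F$ which are uniform in $S$. Write $d(z):=\dist(z,S)$ and $d:=d(a)$, and assume $d\ge100$. Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $B(a,d/8)$ and supported in $B(a,d/4)$, whose $k$-th derivatives are $O(d^{-k})$ for $k\le3$. Define
\[
\psi(w):=\frac1{2\pi}\sum_z\frac{\nu(z)}{z-w},\qquad\cD:=\|\mu\|_2^2+4\sqrt2\sum_z|q_z-q^0_z|^2,\qquad\cD':=\cD+d^{-2}.
\]
The leading term of \eqref{eq:green} is a combination of $1$ and $\bar\eta$, so $q^0_z=O((1+|z-a|)^{-2})$. Consequently
\begin{equation}\label{eq:sumD}
\sum_{|z-a|\ge d/8}D(z)\lesssim\cD' .
\end{equation}
For fixed $S$ we also have $X=O(|z|^{-1})$ and $q_z=O(|z|^{-2})$ at infinity. This makes the boundary terms vanish in all the summations by parts below.

\subsection{Energy Identity and Hardy Inequality}

\begin{lem}\label{lem:energy}
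For every edge $e$ with $d(e)\ge5$, we have $(F-F^0)(e)=\psi(e)+O(\sqrt\cD/d(e))$. Moreover,
\begin{equation}\label{eq:energy}
\cE_S(a)=2\re\psi(a)+O(\sqrt\cD/d),\qquad\cD=2\re\psi(a)+O(\sqrt\cD/d).
\end{equation}
\end{lem}

\begin{proof}
Let $\Psi:=X-X^0=-G\mu$, and note that $\nu(z)=-\sum_\eta\eta\,\mu(z-\eta,\eta)$. Add \eqref{eq:green} over the two orientations of $e$. The main terms give $\psi(e)$. By Cauchy--Schwarz, the errors add up to $O(\|\mu\|_2/d(e))$. Together with \eqref{eq:EF}, this also proves the first formula in \eqref{eq:energy}.

By \eqref{eq:eig}, at each vertex $z$ we have
\[
\sum_\eta|\Psi(z,\eta)|^2-\sum_\eta|(\Lambda\Psi)(z-\eta,\eta)|^2=4\sqrt2\,|q_z-q_z^0|^2 .
\]
Sum over $z$, and use $\Lambda\Psi=\Psi+\mu$ and $\Psi|_S=-X^0|_S$. This gives $\cD=2\re\sum_S\overline{X^0}\mu$. Since $\overline{\mu(z,\eta)}=\eta\mu(z,\eta)$, formula \eqref{eq:green} yields
\[
\overline{X^0(z,\eta)}\,\mu(z,\eta)=-\frac1{2\pi}\re\frac{\eta\mu(z,\eta)}{z-a}+O\Big(\frac{|\mu(z,\eta)|}{|z-a|^2}\Big).
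\]
Summing over $S$ gives the second formula.
\end{proof}

\begin{lem}\label{lem:hardy}
Let $\tilde F:=F-\chi F^0$. For $1\le N\le d$,
\[
\sum_z(\osc_z\tilde F)^2\lesssim\cD',\qquad\sum_e\frac{|F(e)|^2}{(N+d(e))^3}\lesssim N^{-1/2}\cD' .
\]
\end{lem}

\begin{proof}
For $|z-a|\le d/2$, write $\tilde F=(F-F^0)+(1-\chi)F^0$. The exceptional term at $a$ cancels in $F-F^0$, so $\osc_z\tilde F\lesssim|q_z-q^0_z|+d^{-2}$. At all other vertices $\tilde F=F$, and we use Lemma~\ref{lem:local} and \eqref{eq:sumD}. This proves the first bound.

Consider the graph whose vertices are the edges of $\mathbb Z^2$, two being adjacent when they share an endpoint. Inside a box of side $O(r)$, any two of its vertices are at effective resistance $O(\log2r)$. Tile the plane by boxes of side $r\ge1$ and enlarge each by a fixed factor. Since $\tilde F$ vanishes on $S$, we get
\[
\sum_{e:\,d(e)\le r}|\tilde F(e)|^2\lesssim r^2\log(2r)\,\cD' .
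\]
Summing over $r=2^jN$ bounds the weighted sum for $\tilde F$ by $O(N^{-1}\log(2N)\cD')$. The contribution of $\chi F^0$ is $O(d^{-3}\log d)=O(N^{-1/2}d^{-2})$.
\end{proof}

\subsection{Cauchy Formula and the Upper Bound}
Fix a smooth radial probability density $\vartheta$ supported in the unit disc.

\begin{lem}\label{lem:cauchy}
Let $\ell$ be continuous on $\C$ and holomorphic off $K_S$, with $\ell(\infty)=0$ and $\nabla\ell\in L^2$. Then
\[
\Big|\sum_z\nu(z)\,(\ell*\vartheta)(z)+\ell(a)\Big|\lesssim\sqrt{\cD'}\,\|\nabla\ell\|_2+\log d\,\sup_{B(a,d/3)}|\ell'| .
\]
\end{lem}

\begin{proof}
Put $\phi:=\ell*\vartheta$, which equals $\ell$ at distance more than $1$ from $K_S$. Multiply \eqref{eq:CR} by $\phi(z)$ and sum by parts. With $\eta_e$ denoting either direction of the edge $e$,
\[
\sum_z\nu(z)\phi(z)+\ell(z_0+1)=\sum_e\eta_eF(e)\big(\phi(e+\eta_e/2)-\phi(e-\eta_e/2)\big).
\]
Put $b(z):=F(z+\frac12)$, and replace $F(e)$ by the average of $b$ over the two endpoints of $e$. The right-hand side becomes
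\begin{equation}\label{eq:twosums}
\frac12\sum_zb(z)\sum_\eta\eta\,\phi(z+\eta)+O\Big(\sum_z\osc_zF\cdot\sup_{B(z,1)}|\nabla\phi|\Big).
\end{equation}

Let $m(z)^2$ be the mean of $|\nabla\ell|^2$ over $B(z,5+d(z)/2)$. Since $1+d(\cdot)$ varies by a bounded factor on such a disc, $\sum_zm(z)^2\lesssim\|\nabla\ell\|_2^2$. We claim that
\[
\sup_{B(z,1)}|\nabla\phi|\lesssim m(z),\qquad\Big|\sum_\eta\eta\,\phi(z+\eta)\Big|\lesssim\frac{m(z)}{(1+d(z))^2}.
\]
This is clear if $d(z)\le20$. Otherwise $\ell$ is holomorphic on the disc, and the claim follows from Cauchy's estimates, because the sum over $\eta$ annihilates holomorphic polynomials of degree at most two.

By Cauchy--Schwarz and Lemma~\ref{lem:hardy} with $N=1$, the first sum in \eqref{eq:twosums} is $O(\sqrt{\cD'}\|\nabla\ell\|_2)$. In the second sum, use $\osc_zF\le\osc_z\tilde F+\osc_z(\chi F^0)$. The part involving $\tilde F$ is again $O(\sqrt{\cD'}\|\nabla\ell\|_2)$. The other part is supported in $B(a,d/4+1)$, and $\sum_z\osc_z(\chi F^0)\lesssim\log d$. Finally, $|\ell(z_0+1)-\ell(a)|\le\sup_{B(a,d/3)}|\ell'|$.
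\end{proof}

\begin{prop}\label{prop:upper}
Let $K=K_S$, let $U\supset B(a,d/2)$ be $L$-separated, and suppose $d\ge100L$. Then
\[
\cE_S(a)+\cD'+\sup_U|\psi|\lesssim\gamma_K(a).
\]
One may always take $U=B(a,d/2)$ and $L=3$ when $d\geq300$.
\end{prop}

\begin{proof}
Put $\gamma:=\gamma_K(a)$. By Lemma~\ref{lem:cap}, $d^{-2}\lesssim\gamma$, and $\gamma_K(w)\asymp\gamma$ for $w\in U$. Fix $w\in U$, note that $\dist(w,K)\ge d/L$, and take $u$ and $\ell$ from Proposition~\ref{prop:test}. By the mean value property,
\[
2\pi\psi(w)=\sum_z\nu(z)\,(u*\vartheta)(z)-\sum_z\nu(z)\,(\ell*\vartheta)(z).
\]
If $\nu(z)\ne0$, then $\overline{B(z,1)}$ contains a diamond $\Diamond\subset K$. The Poincar\'e inequality gives
\[
|(u*\vartheta)(z)|^2\lesssim\int_\Diamond|u|^2+\int_{B(z,1)}|\nabla\ell|^2+|z-w|^{-4}.
\]
By \eqref{eq:test}, these quantities add up to $O(\gamma)$. So the first sum is $O(\sqrt{\cD\gamma})$.

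We have $|\ell|\lesssim\gamma$ on $U$, and hence $|\ell'|\lesssim\gamma/d$ on $B(a,d/3)$. By Lemma~\ref{lem:cauchy}, the second sum is $O(\sqrt{\cD'\gamma}+\gamma)$. Altogether,
\[
|\psi(w)|\lesssim\sqrt{\cD\gamma}+\gamma,\qquad w\in U .
\]
Taking $w=a$ and using \eqref{eq:energy}, we find $\cD\lesssim\sqrt{\cD\gamma}+\gamma$. Thus $\cD\lesssim\gamma$, and the bounds on $\psi$ and $\cE_S(a)$ follow.
\end{proof}

\section{Identification of the Energy Density}\label{sec:ident}

In this section we assume $d\ge300$. Proposition~\ref{prop:upper} and Lemma~\ref{lem:cap}(a) then give
\begin{equation}\label{eq:apriori}
\cE_S(a)+\cD'+\sup_{B(a,d/2)}|\psi|\lesssim d^{-1},
\end{equation}
so that $\cE_S(a)$, $\cD$ and $2\re\psi(a)$ agree up to $O(d^{-3/2})$.

\subsection{Lower Bounds}
Both lower bounds come from one residue formula for $F^2$.

\begin{prop}\label{prop:residue}
Let $K'\subset K_S$ be compact, and put $r(e):=1+\dist(e,K')$. Let $1\le N\le d$ be such that $N+d(e)\le2r(e)$ for all $e\notin S$. If $f$ is bounded on $\C$ and holomorphic off $K'$, then
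\[
\sum_z(1-\chi(z))\re f(z)\,D(z)=\re\Big(2\psi(a)f(a)-\frac{f'(a)}{2\pi}\Big)+O\Big(N^{-1/2}\cD'\sup_\C|f|+d^{-3/2}\sup_{B(a,d/2)}|f|\Big).
\]
\end{prop}

\begin{proof}
Let $\phi:=(1-\chi)f$. Orient each edge $e$ in the direction $\eta_e\in\{1,i\}$, and put
\[
\nabla_e:=\re\big(\phi(e+\tfrac{\eta_e}2)-\phi(e-\tfrac{\eta_e}2)\big),\qquad\nabla_e^*:=\im\big(\phi(e+\tfrac{i\eta_e}2)-\phi(e-\tfrac{i\eta_e}2)\big).
\]
Note that $\phi$ vanishes near $a$. Summing \eqref{eq:lap} by parts gives $\sum_z\re\phi(z)\,D(z)=-\sum_{e\notin S}J(e)\nabla_e$. Summing the closedness of $J$ against $\im\phi$ over the faces gives $\sum_eJ(e)\nabla^*_e=0$. Hence
\begin{equation}\label{eq:greenid}
\sum_z\re\phi(z)\,D(z)=-\sum_{e\notin S}\re\big(\eta_eF(e)^2\big)(\nabla_e-\nabla^*_e)+\sum_{e\in S}J(e)\nabla^*_e .
\end{equation}
Wherever $\phi$ is smooth, Taylor's formula gives
\[
\nabla_e-\nabla_e^*=2\re\big(\bar\eta_e\bar\partial\phi(e)\big)+O\Big(\sup_{B(e,1)}|\nabla^3\phi|\Big).
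\]

Consider first the edges outside $B(a,d/3)$, near which $\phi=f$. We have
\[
|\nabla_e-\nabla_e^*|\lesssim r(e)^{-3}\sup|f|,\qquad|\nabla^*_e|\lesssim r(e)^{-1}\sup|f| .
\]
These bounds are trivial if $r(e)\le5$, and follow from Cauchy's estimates otherwise. By Lemma~\ref{lem:hardy}, these edges contribute $O(N^{-1/2}\cD'\sup|f|)$ to the first sum in \eqref{eq:greenid}. By Lemma~\ref{lem:closed}, the second sum involves only edges with $r(e)\gtrsim N$, and is $O(N^{-1}\cD\sup|f|)$.

Now consider the edges in $B(a,d/3)$. Only those with $|e-a|\ge d/9$ contribute. For them, \eqref{eq:green}, Lemma~\ref{lem:energy} and \eqref{eq:apriori} give $F(e)=g(e)+O(d^{-3/2})$, where
\[
g(z):=-\frac1{2\pi(z-a)}+\psi(z),\qquad|g|\lesssim d^{-1},\qquad|g'|\lesssim d^{-2}.
\]
Use the identity $\re A\re B+\re(iA)\re(-iB)=\re(AB)$ to combine horizontal and vertical edges, and replace the Riemann sums by integrals. Up to an error $O(d^{-3/2}\sup_{B(a,d/2)}|f|)$, the contribution is
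\[
2\re\int g^2f\,\bar\partial\chi\,d^2z=-2\pi\re\operatorname{Res}_a(g^2f)=\re\Big(2\psi(a)f(a)-\frac{f'(a)}{2\pi}\Big).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:lower}
If $d$ exceeds a large absolute constant, then $\gamma_{K_S}(a)\lesssim\cE_S(a)$.
\end{cor}

\begin{proof}
Take $K'=K_S$ and $N=1$. Let $f$ be extremal, with $f(a)=0$ and $f'(a)=\gamma:=\gamma_{K_S}(a)$, extended by zero to $K_S$. By Lemma~\ref{lem:cap}(b), $|f'|\lesssim\gamma$ on $B(a,d/2)$, so $|f|\lesssim\gamma d$ there. Proposition~\ref{prop:residue} and \eqref{eq:sumD} give $\gamma\lesssim\cD'+\gamma d^{-1/2}$. Thus $\gamma\lesssim\cD'$ for large $d$. Finally, $\cD'\lesssim\cE_S(a)+d^{-2}\lesssim\cE_S(a)$, by \eqref{eq:energy} and Lemma~\ref{lem:single}.
\end{proof}

\begin{cor}\label{cor:liminf}
In the setting of Theorem~\ref{thm:limit}, $\liminf\delta^{-1}\cE_{S_\delta}(a_\delta)\ge\gamma_K(a)/\pi$.
\end{cor}

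\begin{proof}
Take $K'=\delta^{-1}K$ and $N=r_\delta/\delta$. For small $\delta$ we have $1\leq N\le d\asymp\delta^{-1}$, with constants depending on $K$ and $a$. Every $e\notin S_\delta$ satisfies $N\le r(e)$ and $d(e)\le r(e)$, so Proposition~\ref{prop:residue} applies.

Let $f_0$ be extremal for $K'$ at $a_\delta$, extended by zero, with $f_0(a_\delta)=0$ and $f_0'(a_\delta)=\delta\gamma_K(\delta a_\delta)$. For $t\in(0,1)$, the function $f=(1+tf_0)/(1-tf_0)$ has positive real part and is bounded by $2/(1-t)$. Since $D\ge0$, we obtain
\[
0\le2\re\psi(a_\delta)-\frac t\pi\,\delta\,\gamma_K(\delta a_\delta)+o(\delta).
\]
The first term is $\cE_{S_\delta}(a_\delta)+o(\delta)$. Let $\delta\downarrow0$, and then $t\uparrow1$.
\end{proof}

\subsection{Sharp Upper Bound}
We use Garabedian's duality \cite{Ga}, in the form valid for piecewise analytic boundaries (see \cite{YR}). It states that, if a domain $\Omega\ni\infty$ is bounded by finitely many disjoint piecewise analytic Jordan curves, then
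\begin{equation}\label{eq:garabedian}
2\pi\gamma(\hat\C\setminus\Omega)=\inf\Big\{\int_{\partial\Omega}|g|^2|dz|:\ g\text{ holomorphic near }\overline\Omega,\ g(\infty)=1\Big\}.
\end{equation}

\begin{prop}\label{prop:limsup}
In the setting of Theorem~\ref{thm:limit}, $\limsup\delta^{-1}\cE_{S_\delta}(a_\delta)\le\gamma_K(a)/\pi$.
\end{prop}

\begin{proof}
Let $P\not\ni a$ be a compact neighbourhood of $K$ bounded by finitely many disjoint simple polygons with horizontal and vertical sides. Let $S$ be the set of edges with an endpoint in $\delta^{-1}P$. For small $\delta$ we have $S_\delta\subset S$. Also, $\gamma_P(a)\to\gamma_K(a)$ as $P\downarrow K$, by Montel's theorem. So it suffices to show that every subsequential limit $E$ of $\delta^{-1}\cE_S(a_\delta)$ is at most $\gamma_P(a)/\pi$. Such limits are finite by \eqref{eq:apriori}.

Let $\Omega$ be the component of $\hat\C\setminus P$ containing $a$. Apply \eqref{eq:garabedian} to the image of $\Omega$ under $z\mapsto1/(z-a)$. For an admissible $g$, put $u(z):=\frac1{z-a}\,g(\frac1{z-a})$ near $\overline\Omega$, and $u:=0$ near the closures of the other components. Then
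\[
\mathcal I:=\int_{\partial\Omega}|u|^2|dz|
\]
can be made arbitrarily close to $2\pi\gamma_P(a)$. The function $\ell:=u-\frac1{z-a}$ is holomorphic near the closure of $\C\setminus P$ and vanishes at $\infty$. Extend it smoothly to $\C$, and set
\[
\ell_\delta(z):=\delta\ell(\delta z),\qquad u_\delta(z):=\frac1{z-a_\delta}+\ell_\delta(z).
\]
Since $\|\nabla\ell_\delta\|_2=O(\delta)$ and $\sup|\nabla\ell_\delta|=O(\delta^2)$, Lemma~\ref{lem:cauchy} gives, along the subsequence,
\[
\re\sum_z\nu(z)u_\delta(z)=2\pi\re\psi(a_\delta)-\delta\re\ell(a)+o(\delta)=\delta\big(\pi E-\re\ell(a)\big)+o(\delta).
\]

The left-hand side is the sum of $\re(\eta F_z(\eta)u_\delta(z))$ over the pairs $(z,\eta)$ with $z\notin\delta^{-1}P$ and $z+\eta\in\delta^{-1}P$. By \eqref{eq:bc}, the square of such a term is $\frac12|F_z(\eta)|^2\big(|u_\delta|^2-\re(\eta u_\delta^2)\big)$. There is one pair per unit length of $\delta^{-1}\partial P$, and $\eta$ is the normal pointing into $P$. By Cauchy--Schwarz and $\|\mu\|_2^2\le\cD=\delta E+o(\delta)$,
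\[
\big(\pi E-\re\ell(a)\big)^2\le\frac E2\int_{\partial\Omega}\big(|u|^2-\re(\eta u^2)\big)|dz|=\frac E2\big(\mathcal I-4\pi\re\ell(a)\big).
\]
The last step is the residue theorem. The terms linear in $\re\ell(a)$ cancel, so $\pi^2E^2\le E\mathcal I/2$. Letting $\mathcal I\to2\pi\gamma_P(a)$ gives $E\le\gamma_P(a)/\pi$.
\end{proof}

\section{Analysis of the Mixing Coefficients}\label{sec:mixing}

We now pass from single edges to general events. In this section $K=K_S$ unless stated otherwise, and $\|\cdot\|_1$ is the trace norm.

\subsection{Reduction to a Trace Norm}
Let $\mix^*$ be defined like $\mix$, with $\PP^1_S$ in place of $\PP^0_S$. By self-duality it is the coefficient $\mix$ of the dual edges, which have the same diamonds. So the upper bounds on $\mix$ in terms of capacity proved below hold for $\mix^*$ as well.

\begin{lem}\label{lem:reduce}
Let $Q$ be a finite set of vertices containing all endpoints of the edges of $S$. Suppose that $V$ contains every edge with both endpoints in $Q$, and let $T$ be the set of edges with exactly one endpoint in $Q$. Then
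\[
1+\mix(S,V)\le\exp\|\Delta_{TT}\|_1,\qquad\tv(S,V)\le2\mix(S,V)+\mix^*(S,V).
\]
\end{lem}

\begin{proof}
Let $\mathcal F$ be the $\sigma$-algebra of the edges outside $V$. By comparison of boundary conditions,
\[
\frac{d\PP^0_S}{d\PP}\bigg|_{\mathcal F}=\frac{\PP[S\text{ closed}\mid\mathcal F]}{\PP[S\text{ closed}]}\le\frac{\PP[S\text{ closed}\mid T\text{ closed}]}{\PP[S\text{ closed}]}=\frac{\PP^0_S[T\text{ closed}]}{\PP[T\text{ closed}]}.
\]
The first bound now follows from Proposition~\ref{prop:det}, \eqref{eq:accretive} and $|\det(I+B)|\le e^{\|B\|_1}$.

On $\mathcal F$, the total variation distances from $\PP$ to $\PP^0_S$ and to $\PP^1_S$ are at most $\mix$ and $\mix^*$. On the edges outside $S$, the density of $\PP^\xi_S$ with respect to $\PP^0_S$ is proportional to $2^{-k}$, where $k$ is the number of clusters lost when the edges of $\xi$ are opened. This is an increasing function, and hence so is its conditional expectation given $\mathcal F$. The distance between $\PP^\xi_S$ and $\PP^0_S$ on $\mathcal F$ is therefore attained on an increasing event $A$. For this event,
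\[
\PP^\xi_S[A]-\PP^0_S[A]\le\PP^1_S[A]-\PP^0_S[A]\le\mix+\mix^*.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:trace}
Let $U$ be a connected open set with $\diam U\le LR$ and $\dist(U,K)\ge R/L$. Let $T\subset U$ be a set of edges with $\dist(T,\partial U)\ge R/L$. If $R$ is large in terms of $L$, then
\[
\|\Delta_{TT}\|_1\le C(L)\,|T|\max_{a\in T}\gamma_K(a).
\]
\end{lem}

\begin{proof}
Let $\gamma$ denote the maximum; constants may depend on $L$. For $a\in T$, the set $U\cup B(a,d(a)/2)$ is $L'$-separated for some $L'=L'(L)$. For $e\in U$ we have $d(e)^{-1}\lesssim d(a)^{-1}\lesssim\sqrt\gamma$. By \eqref{eq:EF}, Lemma~\ref{lem:energy} and Proposition~\ref{prop:upper},
\[
|\Delta(\vec e,\vec a)|\lesssim\gamma\qquad\text{for }e\in U,\ a\in T .
\]
Let $\chi_1$ be $O(1/R)$-Lipschitz, equal to $1$ within distance $R/3L$ of $T$, and to $0$ beyond distance $2R/3L$. The columns of $\Delta$ are annihilated by $I-\Lambda$ off $S$. Hence
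\[
\chi_1\Delta=G(I-\Lambda)\chi_1\Delta=G\,[\chi_1,\Lambda]\,\Delta .
\]
The commutator has entries $O(1/R)$. Its nonzero rows are indexed by a set $W$ of $O(R^2)$ edges at distance $\gtrsim R$ from $T$. Thus $\Delta_{TT}=G_{TW}\,([\chi_1,\Lambda]\Delta)_{WT}$. The two factors have entries $O(1/R)$ and $O(\gamma/R)$. Their Hilbert--Schmidt norms are therefore $O(|T|^{1/2})$ and $O(\gamma|T|^{1/2})$.
\end{proof}

\subsection{Proofs of the Mixing Estimates}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Put $\theta:=\gamma(K)/R\le2$. Take $U=\{3R/2<|z|<6R\}$. By Lemmas~\ref{lem:trace} and~\ref{lem:cap}(c), every set of edges $T\subset\{2R\le|z|\le5R\}$ satisfies
\begin{equation}\label{eq:tracebound}
\|\Delta_{TT}\|_1\lesssim\theta\,|T|/R .
\end{equation}
For the upper bounds, apply Lemma~\ref{lem:reduce} with $Q=\mathbb Z^2\cap B(0,3R)$, for which $|T|=O(R)$.

For the lower bound, let $k$ be a large integer. For $R\ge R_0(k)$, let $T$ consist of $\asymp R/k$ edges on the real segment $(4R,5R)$, spaced $k$ apart. By Proposition~\ref{prop:det}, \eqref{eq:green} and Hilbert's inequality, $\|G_{TT}-\frac1{2p}I\|\lesssim1/k$. By Theorem~\ref{thm:uniform} and Lemma~\ref{lem:cap}(c),
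\[
\tr\Delta_{TT}=\sum_{a\in T}\cE_S(a)\gtrsim\theta/k,
\]
while $\|\Delta_{TT}\|_1\lesssim\theta/k$ by \eqref{eq:tracebound}. Therefore
\[
2\log\frac{\PP^0_S[T\text{ closed}]}{\PP[T\text{ closed}]}=2p\tr\Delta_{TT}+O\big(k^{-1}\|\Delta_{TT}\|_1+\|\Delta_{TT}\|_1^2\big)\ge\frac{c\,\theta}k-\frac{C\theta}{k^2}.
\]
Fixing $k$ large enough completes the proof.
\end{proof}

\begin{prop}\label{prop:invisible}
Let $(S_\delta)$ discretise a compact set $K$ with $\gamma(K)=0$. Then $\mix(S_\delta,\delta^{-1}V)$ and $\tv(S_\delta,\delta^{-1}V)$ tend to $0$ for every open $V\supset K$.
\end{prop}

\begin{proof}
Choose a compact polygonal neighbourhood $P\subset V$ of $K$, and let $Q=\mathbb Z^2\cap\delta^{-1}P$. The corresponding set $T$ in Lemma~\ref{lem:reduce} has $O(\delta^{-1})$ edges. Since $\gamma(K)=0$, the set $\C\setminus K$ is connected. So $\partial P$ has a connected open neighbourhood $U_0$ which is relatively compact in $\C\setminus K$.

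Lemma~\ref{lem:trace} applies with $R=\delta^{-1}$, $U=\delta^{-1}U_0$ and a fixed $L$. By Montel's theorem, $\max_T\gamma_{K_{S_\delta}}=o(\delta)$, so $\|\Delta_{TT}\|_1\to0$. The same holds on the dual lattice, and Lemma~\ref{lem:reduce} gives the result.
\end{proof}

\appendix
\section{Full-Plane Green's Function}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Regard the Fourier variable $k\in[-\pi,\pi]^2$ as a complex number. The symbol of $\Lambda$ is $\hat\Lambda(k)=\operatorname{diag}(e^{i\re(\bar k\eta)})\,M$. By \eqref{eq:eig}, a fixed vector of $\hat\Lambda(k)$ must lie in $\operatorname{span}\{1,\bar\eta\}$. A nonzero vector of this space vanishes for at most one value of $\eta$, so it can be fixed only if $k=0$. Hence $I-\hat\Lambda(k)$ is invertible for $k\ne0$.

Near $k=0$, split the space into $\operatorname{span}\{1,\bar\eta\}$ and its orthogonal complement. The block of $I-\hat\Lambda(k)$ on the complement is $(1+x^2)I+O(|k|)$, and the off-diagonal blocks are $O(|k|)$. Up to $O(|k|^2)$, the remaining block acts by $1\mapsto-\frac i2k\bar\eta$ and $\bar\eta\mapsto-\frac i2\bar k$. The projection of the indicator of $\eta'$ onto $\operatorname{span}\{1,\bar\eta\}$ is $\frac14(1+\eta'\bar\eta)$. Schur's formula therefore gives
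\[
(I-\hat\Lambda(k))^{-1}(\eta,\eta')=\frac{i\eta'}{2k}+\frac{i\bar\eta}{2\bar k}+\varrho(k),\qquad|\nabla^j\varrho(k)|=O(|k|^{-j})\quad(j\le3).
\]
In particular the inverse is integrable. Since $\hat\Lambda$ is a contraction, $\|(I-t\hat\Lambda)^{-1}\|\le2\|(I-\hat\Lambda)^{-1}\|$. By dominated convergence, $G$ exists and is the inverse Fourier transform of $(I-\hat\Lambda)^{-1}$. The identities $(I-\Lambda)G=G(I-\Lambda)=I$ pass to the limit because $\Lambda$ has finite range.

Finally, localise near $k=0$ with a smooth cutoff, which changes the asymptotics only by rapidly decaying terms. The inverse Fourier transform of $i/(2k)$ on the plane is $-1/(4\pi z)$, and that of $i/(2\bar k)$ is $-1/(4\pi\bar z)$. For $\varrho$, split the integral smoothly at $|k|=1/|z|$ and integrate by parts three times in the outer region. Both parts are $O(|z|^{-2})$.
\end{proof}

\end{document}
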